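\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fcg}{\mathcal{C}^{\dagger}}
\newcommand{\fd}{d^{\dagger}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}{\setminus}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\homeo}{Homeo}
\DeclareMathOperator{\deck}{Deck}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\genus}{genus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}

\title[Bounded orbits in the fine curve graph]{Fully essential limits and bounded orbits in the fine curve graph}
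\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which homeomorphisms of a closed orientable surface of genus at least two act elliptically on its fine curve graph. A map isotopic to the identity is elliptic exactly when its orbits have uniformly bounded deviations across some simple closed geodesic. This completes, in higher genus, a classification previously known for the torus. The result extends to arbitrary groups of homeomorphisms, in arbitrary isotopy classes: orbits are bounded if and only if, in some finite covering, a subgroup of finite index preserves a connected open set which is essential but not fully essential. The main tool is a dichotomy for Hausdorff limits of the images of a continuum, modelled on the fully essential dynamics of Koropecki and Tal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

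\section*{Introduction}

One way to measure how a surface homeomorphism interacts with the topology of the surface is to watch what it does to curves. If curves are taken up to isotopy one obtains Nielsen--Thurston theory, where maps isotopic to the identity are invisible. Bowden, Hensel and Webb \cite{bhw} proposed to keep the curves themselves. The \emph{fine curve graph} $\fcg(S)$ of a closed orientable surface $S$ of genus at least two has a vertex for each essential simple closed curve, and an edge for each pair of disjoint curves. (We allow topological curves, as in \cite{bhmmw}.) This graph is Gromov hyperbolic, and $\homeo(S)$ acts on it by isometries. A homeomorphism is called \emph{hyperbolic} if its orbits in the graph have positive linear drift, \emph{elliptic} if they are bounded, and \emph{parabolic} otherwise. The basic problem is to recognize these three types from the dynamics on $S$.

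For the torus, where the graph is defined slightly differently, the problem is solved. Bowden, Hensel, Mann, Militon and Webb \cite{bhmmw} showed that a map isotopic to the identity is hyperbolic exactly when its rotation set has interior, and they found parabolic maps. Guih\'eneuf and Militon \cite{gm-par} then showed that the elliptic maps are those with bounded deviations in a rational direction. In higher genus, they proved in \cite{gm-hyp} that a map isotopic to the identity is hyperbolic exactly when it is isotopic to a pseudo-Anosov map relative to a finite invariant set. As far as we know, telling elliptic maps from parabolic ones has remained open in higher genus. There are criteria for bounded deviations on these surfaces, due to Guih\'eneuf and Tal \cite{gt}, but they start from rotational information. Such information cannot decide the question, since there are parabolic maps with trivial rotation set (see Section \ref{sec:example}).

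We solve this problem using an idea of Koropecki and Tal \cite{kt-strictly,kt-fully}. Call an open set \emph{inessential} if all its loops are contractible in $S$, and an arbitrary set inessential if it has an inessential neighborhood. Other sets are \emph{essential}, and a set is \emph{fully essential} if its complement is inessential. Koropecki and Tal organize area-preserving dynamics around an alternative. Either the orbit of an open set fails to be fully essential, and then it is homotopically bounded (provided the periodic points are not too abundant), or it is fully essential, and then it must meet every other essential set. We carry this alternative from orbits of open sets to \emph{Hausdorff limits of images of continua}. In that setting the boundedness comes from compactness, so no invariant measure is needed.

Fix a hyperbolic metric on $S$, with universal covering $\pi\colon\D\to S$. The \emph{natural lift} of a map isotopic to the identity is the lift that commutes with the deck transformations.

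\begin{theoremain}\label{th:map}
Let $S$ be a closed orientable surface of genus at least two, and let $f\colon S\to S$ be a homeomorphism isotopic to the identity, with natural lift $\hat f$. Then $f$ acts elliptically on $\fcg(S)$ if and only if there are a simple closed geodesic $\alpha$ and a number $M$ such that, for all $z\in\D$ and $n\in\Z$, at most $M$ lifts of $\alpha$ separate $z$ from $\hat f^n(z)$.
\end{theoremain}

Together with \cite{gm-hyp}, this identifies all three types. The parabolic maps isotopic to the identity are those which have unbounded deviations across every simple closed geodesic and are not isotopic to a pseudo-Anosov map relative to any finite invariant set.

Theorem \ref{th:map} is a special case of a statement about groups, which needs two definitions. Two isotopic curves $a,b$ have a \emph{crossing number} $\delta(a,b)$, which measures how far a lift of $b$ penetrates the tree dual to the lifts of $a$ (see \S\ref{sec:crossing}). A curve $c$ is \emph{bounded} for a group $G\subset\homeo(S)$ if the elements of $G$ preserving its isotopy class form a subgroup of finite index on which $\delta(c,g(c))$ is bounded. A \emph{virtual lift} of $G$ to a finite covering $S'\to S$ is a group of homeomorphisms of $S'$ which consists of lifts of elements of $G$ and projects onto a subgroup of finite index.

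\begin{theoremain}\label{th:group}
Let $S$ be a closed orientable surface of genus at least two. For any subgroup $G$ of $\homeo(S)$, the following are equivalent:
\begin{itemize}
\item[(1)] The orbits of $G$ in $\fcg(S)$ are bounded;
\item[(2)] $G$ has a bounded curve;
\item[(3)] Some virtual lift of $G$ to a finite covering preserves a connected open set which is essential but not fully essential.
\end{itemize}
\end{theoremain}

Nothing is assumed about isotopy classes, regularity or finite generation. The theorem is a counterpart for homeomorphisms of a consequence of Ivanov's work \cite{ivanov}: a group of mapping classes with bounded orbits in the usual curve graph is finite or reducible. It does not follow from Theorem \ref{th:map}, because a group all of whose elements are elliptic may have unbounded orbits (Section \ref{sec:example}).

The difficult implication is (1)$\Rightarrow$(2). It rests on the following mixing property.

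\begin{theoremain}\label{th:limit}
Suppose that $G\subset\homeo(S)$ has no bounded curve. Let $G'$ be a virtual lift of $G$ to a finite covering $S'$, and let $X_1,\dots,X_m\subset S'$ be essential continua. Then there is a sequence $g_n\in G'$ such that, for every $i$, the sets $g_n(X_i)$ converge in the Hausdorff metric to a fully essential continuum.
\end{theoremain}

The coverings matter here. The group of homeomorphisms supported off a non-separating curve fixes a vertex of $\fcg(S)$, and yet it can make another curve converge to all of $S$.

For area-preserving maps, our results show that the fine curve graph detects the notion of \emph{fully essential dynamics} of \cite{kt-fully}, which is recalled in Section \ref{sec:applications}. See \cite{gst} for recent work on that notion in the relatively pseudo-Anosov case.

\begin{corollarymain}\label{cor:area}
Let $f\colon S\to S$ be an area-preserving homeomorphism isotopic to the identity, with $\fix(f^n)$ inessential for every $n>0$. Then $f$ is hyperbolic or parabolic if and only if its natural lift to every finite covering of $S$ has fully essential dynamics.
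\end{corollarymain}

The last application fails on the torus, as the group of translations shows.

\begin{corollarymain}\label{cor:minimal}
A group acting minimally on $S$ has unbounded orbits in $\fcg(S)$.
\end{corollarymain}

We now describe the proofs and the layout of the paper. Section \ref{sec:prelim} introduces crossing numbers and attaches to each essential continuum an integer $\kappa$, which measures how much of the surface it fills. Section \ref{sec:distance} contains two estimates for distances in $\fcg(S)$. The first is a version of the crossing number bound of \cite{bhmmw}. The second is a variant of Hempel's covering trick \cite{hempel}, which was also used for fine curve graphs in \cite{bhmmw}. Section \ref{sec:descent} shows that a bounded curve in a finite covering produces one in $S$.

The central step is in Section \ref{sec:limit}. In the closure of the orbit of a continuum we choose an element with maximal $\kappa$. If it is not fully essential, then semicontinuity and compactness confine its whole orbit to finitely many subsurfaces, and this yields a bounded curve. Theorem \ref{th:limit} follows. Hausdorff limits also underlie the argument of Kobayashi and Luo for the unboundedness of the usual curve graph (see \cite{mm}), but there the limits are geodesic laminations.

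In Section \ref{sec:bounded} we prove Theorems \ref{th:map} and \ref{th:group}. Bounded orbits force the lifted curves to avoid fixed annuli in one fixed covering, and Theorem \ref{th:limit} rules this out unless there is a bounded curve. The corollaries are proved in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $S$ is a closed connected orientable hyperbolic surface. Finite coverings are connected and carry the lifted metric, so all that is said about $S$ applies to them. We write $\homeo_0(S)$ for the group of homeomorphisms isotopic to the identity, and $\fd$ for the distance in $\fcg(S)$.

\subsection{Curves and their lifts}

The facts in this subsection are classical \cite{casson,epstein,fm}. A \emph{curve} is an essential simple closed curve. A \emph{line} is a complete geodesic of $\D$, and two lines \emph{cross} if they meet in exactly one point.

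Every curve $c$ is isotopic to a unique simple closed geodesic, whose set of lifts we denote by $\cL(c)$. Distinct lines of $\cL(c)$ are at distance bounded away from zero. For each $A\in\cL(c)$ there is exactly one lift $c_A$ of $c$ with the same endpoints as $A$, and it stays at uniformly bounded distance from $A$. For $A\neq B$ in $\cL(c)$ put
\[
d_c(A,B)=1+\#\{C\in\cL(c): C\text{ separates }A\text{ from }B\},
\]
and put $d_c(A,A)=0$. If $B$ separates $A$ from $C$, then $d_c(A,C)=d_c(A,B)+d_c(B,C)$.

Any lift $\hat g$ of a homeomorphism $g$ extends to the closed disk. For a line $A$, we let $\hat g_*A$ be the line whose endpoints are the images of those of $A$. For a closed half-plane $H$, we let $\hat g_*H$ be the closed half-plane whose arc at infinity is the image of that of $H$. The map $\hat g_*$ preserves crossing and separation of lines, and it sends $\cL(c)$ onto $\cL(g(c))$. If $g\in\homeo_0(S)$ and $\hat g$ is the natural lift, then $\hat g_*$ is the identity.

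\subsection{Crossing numbers and bounded curves}\label{sec:crossing}

Let $a$ and $b$ be isotopic curves, so that $\cL(a)=\cL(b)$. Their \emph{crossing number} $\delta(a,b)$ is the least $N\geq0$ such that
\[
a_A\cap b_B=\emptyset\quad\text{whenever}\quad d_a(A,B)>N.
\]
It is finite, because lifts stay close to their lines and the lines are uniformly separated. It is symmetric, it vanishes when $a$ and $b$ are equal or disjoint, and $\delta(g(a),g(b))=\delta(a,b)$ for every homeomorphism $g$.

\begin{lemma}\label{lem:delta}
\begin{itemize}
\item[(1)] If $a,b,c$ are isotopic, then $\delta(a,c)\leq\delta(a,b)+\delta(b,c)+1$.
\item[(2)] Let $\alpha$ be a simple closed geodesic, and suppose that $g(\alpha)$ is isotopic to $\alpha$ with $\delta(\alpha,g(\alpha))\leq N$. Let $H,H'$ be disjoint closed half-planes bounded by lines $A,B\in\cL(\alpha)$ with $d_\alpha(A,B)>N$. Then $\hat g(H)\cap\hat g_*H'=\emptyset$ for every lift $\hat g$ of $g$.
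\end{itemize}
\end{lemma}

\begin{proof}
(1) Suppose that $d_a(A,C)>\delta(a,b)+\delta(b,c)+1$. There is a line $B$ separating $A$ from $C$ with $d_a(A,B)=\delta(a,b)+1$, and then $d_a(B,C)>\delta(b,c)$. So $b_B$ misses both $a_A$ and $c_C$. It separates their endpoints, so it separates them.

(2) The set $\hat g(A)$ is the lift of $g(\alpha)$ associated with $\hat g_*A$, so it misses $\hat g_*B$. Its endpoints lie outside the arc at infinity of $\hat g_*H'$, so it misses $\hat g_*H'$. Hence the connected set $\hat g_*H'$ lies on one side of $\hat g(A)$. Comparing arcs at infinity, this is not the side $\hat g(H)$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $G\subset\homeo(S)$ be a group and $c$ a curve.
\begin{itemize}
\item[(1)] The curve $c$ is bounded for $G$ if and only if there are curves $c_1,\dots,c_k$ and a number $N$ such that each $g(c)$, $g\in G$, is isotopic to some $c_i$ with $\delta(g(c),c_i)\leq N$.
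\item[(2)] Boundedness depends only on the isotopy class of $c$, and it is unaffected if $G$ is replaced by a subgroup of finite index.
\item[(3)] If $G\subset\homeo_0(S)$, then $c$ is bounded if and only if the number of lines of $\cL(c)$ separating $z$ from $\hat g(z)$ is bounded over all $z\in\D$ and all natural lifts $\hat g$ of elements of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a subgroup $G_0$ of finite index preserves the class of $c$, with $\delta(c,g(c))\leq N$ on $G_0$. Write $G=\bigcup_i h_iG_0$. Then the condition in (1) holds with $c_i=h_i(c)$. Conversely, that condition makes the orbit of the class finite, and Lemma \ref{lem:delta}(1) bounds $\delta(c,g(c))$ on its stabilizer. This proves (1) and the second half of (2). For the first half, apply Lemma \ref{lem:delta}(1) to $c'$, $c$, $g(c)$, $g(c')$, where $c'$ is isotopic to $c$.

For (3) we may take $c$ to be a geodesic. Suppose that $\delta(c,g(c))\leq N$. If $N+2$ lines separated $z$ from $\hat g(z)$, the first and the last would contradict Lemma \ref{lem:delta}(2). Conversely, if $z\in A$ and $\hat g(z)\in B$, then every line separating $A$ from $B$ separates $z$ from $\hat g(z)$. So a bound $M$ on the number of such lines gives $\delta(c,g(c))\leq M+1$.
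\end{proof}

\subsection{Essential continua and their carriers}

An essential open set contains a curve. Hence a compact set is fully essential exactly when it meets every curve. In the compact space of continua of $S$, with the Hausdorff metric, the essential continua form a closed subset, and so do the fully essential ones. Indeed, lying in a given inessential open set and missing a given curve are open conditions.

By a \emph{subsurface} we mean a compact connected two-dimensional submanifold $Y\subset S$ all of whose boundary components are essential. We allow $Y=S$. Put
\[
\kappa(Y)=\genus(Y)-\chi(Y)\geq0.
\]

\begin{lemma}\label{lem:collar}
If $Y\subset\inter Y'$ are subsurfaces, then $\kappa(Y)\leq\kappa(Y')$. If equality holds, then $Y'\sm\inter Y$ is a disjoint union of annuli, each joining a component of $\partial Y$ to a component of $\partial Y'$. In particular, $\kappa(Y)<\kappa(S)$ when $Y\neq S$.
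\end{lemma}

\begin{proof}
Each component of $Y'\sm\inter Y$ meets $\partial Y$, and none is a disk. So $\chi(Y')\leq\chi(Y)$, with equality only if all components are annuli. Also $\genus(Y)\leq\genus(Y')$, and this inequality is strict if one of those annuli has both boundary circles in $\partial Y$.
\end{proof}

Let $X$ be an essential continuum. A \emph{carrier} of $X$ is a subsurface containing $X$ in its interior. Let $\kappa(X)$ be the least value of $\kappa$ on the carriers of $X$, and call a carrier \emph{minimal} if it attains this value. The function $\kappa$ takes finitely many values. It is invariant under homeomorphisms and monotone under inclusion. It is also upper semicontinuous, since a carrier of $X$ carries all continua near $X$.

Carriers are produced by filling. Let $W$ be a compact connected submanifold with $X\subset\inter W$. Each inessential component of $\partial W$ bounds a disk, which cannot contain $W$ because $W$ is essential. Adding these disks to $W$ gives a carrier $\Fill(W)$. A curve that misses $W$ also misses $\Fill(W)$, since it cannot lie in a disk.

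\begin{lemma}\label{lem:carrier}
Let $X$ be an essential continuum.
\begin{itemize}
\item[(1)] $X$ is fully essential if and only if $\kappa(X)=\kappa(S)$.
\item[(2)] If $Y$ and $Y'$ are minimal carriers of $X$, then each component $\gamma$ of $\partial Y$ is isotopic to a component $\gamma'$ of $\partial Y'$ with $\delta(\gamma,\gamma')\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $X$ has a carrier $Y\neq S$, it misses the curves of $\partial Y$. If $X$ misses a curve, choose $W$ missing that curve; then $\Fill(W)$ is a carrier different from $S$. Now apply Lemma \ref{lem:collar}.

(2) Choose $W\subset\inter Y\cap\inter Y'$. The carrier $Y''=\Fill(W)$ is connected and misses $\partial Y$ and $\partial Y'$, so it lies in $\inter Y\cap\inter Y'$. By minimality and Lemma \ref{lem:collar}, all three carriers have the same $\kappa$. By the equality case of that lemma, $\gamma$ is disjoint from and isotopic to a component $\gamma''$ of $\partial Y''$, which is disjoint from and isotopic to a component $\gamma'$ of $\partial Y'$. Lemma \ref{lem:delta}(1) gives $\delta(\gamma,\gamma')\leq1$.
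\end{proof}

\section{Two estimates for the distance}\label{sec:distance}

\subsection{An upper bound}

\begin{proposition}\label{pro:upper}
If $a$ and $b$ are isotopic curves, then $\fd(a,b)\leq2\delta(a,b)+8$.
\end{proposition}

\begin{proof}
Replace $a$ by a smooth parallel curve disjoint from $a$, and do the same for $b$, making the two new curves transverse. This costs $2$ in distance and raises $\delta$ by at most $2$. So it suffices to show that $\fd(a,b)\leq2N+2$ when $a$ and $b$ are smooth and transverse and $\delta(a,b)\leq N$.

Orient $a$. An arc of $b$ between consecutive points of $a\cap b$ is \emph{returning} if it lifts to an arc with both endpoints on the same lift of $a$. Such an arc leaves and returns on the same side of $a$, and it cuts off a disk from the surface obtained by cutting $S$ along $a$ \cite{epstein}. Two of these disks on the same side are disjoint or nested, and any arc of $b\sm a$ inside one of them is returning.

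Push $a$ to its left, beyond all the disks on that side. We get a curve $a'$ which is disjoint from $a$ and transverse to $b$. For $A,B\in\cL(a)$, the points of $b_A\cap a'_B$ correspond to those points of $b_A\cap a_B$ which are not endpoints of lifted returning arcs on the left. We call this a \emph{left move}, and we define right moves in the same way.

If $N=0$, then $b_A$ meets no lift of $a$ other than $a_A$. So every point of $a\cap b$ is an endpoint of a returning arc on the left, and one left move gives a curve disjoint from $b$. Thus $\fd(a,b)\leq2$.

Suppose that $N\geq1$ and $d_a(A,B)=N$. Let $P$ be the side of $a_B$ that does not contain $a_A$. Both ends of $b_A$ lie outside $P$. Any lift $a_C\subset P$ has $d_a(A,C)>N$, so it misses $b_A$. Hence each component of $b_A\cap P$ is a lifted returning arc, and each point of $b_A\cap a_B$ is an endpoint of one. If $P$ is on the left of $a_B$, a left move removes all these points. If $P$ is on the right, a right move removes them, and this remains true after a left move, since moves do not increase $\delta$. So a left move followed by a right move gives a curve $a''$ with $\fd(a,a'')\leq2$ and $\delta(a'',b)\leq N-1$. We conclude by induction on $N$.
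\end{proof}

\subsection{Separating curves in a covering}

For an integer $R\geq1$, let $S_R\to S$ be the covering associated with the intersection of all subgroups of $\pi_1(S)$ of index at most $2^R$. This subgroup is characteristic and has finite index. So $S_R$ is a finite covering to which every homeomorphism lifts, and it covers every covering of degree at most $2^R$.

\begin{proposition}\label{pro:cover}
Let $E\subset S$ be a compact essential annulus and $a$ a curve disjoint from $E$. If $\fd(a,b)\leq R$, then some component of the preimage of $b$ in $S_R$ misses some component of the preimage of $E$.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $k$, for all surfaces at once. If $c_0,\dots,c_k$ are curves with $E\cap c_0=\emptyset$ and $c_i\cap c_{i+1}=\emptyset$, then in some covering of degree at most $2^k$ a component of the preimage of $E$ misses a component of the preimage of $c_k$. The proposition follows by passing to $S_R$.

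The case $k=0$ is trivial. Let $k\geq1$. If $E$ and $c_1$ lie in different components of $S\sm c_0$, then they are disjoint, and we simply drop $c_0$.

Otherwise they lie in the same component $\Sigma$. There is a non-separating curve $e$ disjoint from $\Sigma$: take $c_0$ if it is non-separating, and a curve in the other component if not. Intersection with $e$ modulo $2$ defines a connected double covering in which the preimage of $\Sigma$ consists of two disjoint copies of $\Sigma$. Lift $E$ to the first copy and $c_1$ to the second. For $i\geq2$, choose any component of the preimage of $c_i$. The inductive hypothesis applies to this shorter chain in the double covering.
\end{proof}

\section{Bounded curves and finite coverings}\label{sec:descent}

A simple curve in a covering may project to a curve with self-intersections. We show that when the curve is bounded, so is the boundary of the subsurface filled by its projection.

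\begin{proposition}\label{pro:descent}
Let $G'$ be a virtual lift of $G$ to a finite covering $p\colon S'\to S$. If $G'$ has a bounded curve, then so does $G$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bounded}(2) we may assume that the bounded curve is a geodesic $\alpha'$, that $G'$ projects onto $G$, and that every $g'\in G'$ preserves the class of $\alpha'$ with $\delta(\alpha',g'(\alpha'))\leq N$. Regard $\D$ as the universal covering of both surfaces. Let $\hat G$ and $\hat G'$ be the groups of all lifts to $\D$ of elements of $G$ and $G'$, so that $\hat G=\deck(\pi)\,\hat G'$.

The family $\cA_1=\cL(\alpha')$ has finitely many images $\cA_1,\dots,\cA_k$ under $\deck(\pi)$. Their union $\cA$ is the set of lifts of the closed geodesic $p(\alpha')$. Given $\hat g\in\hat G$ and $\tau\in\deck(\pi)$, we can write $\hat g\tau=\tau'\hat h$ with $\tau'\in\deck(\pi)$ and $\hat h\in\hat G'$. Therefore $\hat g_*$ permutes $\cA$. For the same reason, the conclusion of Lemma \ref{lem:delta}(2) holds for $\hat g$ and any two lines of one family $\cA_i$ that are separated by at least $N$ lines of that family. Put $K=k(N+2)$.

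\begin{claim}\label{claim:sep}
If at least $K$ lines of $\cA$ separate two connected sets $E,E'\subset\D$, then there are closed half-planes $H\supset E$ and $H'\supset E'$ such that $\hat g(H)\cap\hat g_*H'=\emptyset$ for all $\hat g\in\hat G$.
\end{claim}

Indeed, $N+2$ of these lines belong to one family. They are disjoint, hence linearly ordered between $E$ and $E'$. We take the half-planes bounded by the first and the last.

Let $Z$ be a connected component of the union of the lines of $\cA$. Let $\Lambda(Z)\subset\partial\D$ be the closure of the set of endpoints of its lines, and let $C(Z)\subset\D$ be the convex hull of $\Lambda(Z)$. The stabilizer of $Z$ in $\deck(\pi)$ acts cocompactly on $Z$. So it is a finitely generated Fuchsian group without parabolic elements, and its limit set is $\Lambda(Z)$. All components are translates of one another.

\begin{claim}\label{claim:cross}
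If a line $\ell$ separates two points of $\Lambda(Z)$, then $\ell$ crosses a line of $Z$.
\end{claim}

Suppose not. Then each line of $Z$ lies in one of the two closed sides of $\ell$. Two lines of $Z$ that cross each other are different from $\ell$ and lie in the same side. Any two lines of $Z$ are joined by a chain of crossings, so $Z$ lies in one closed side, and so does $\Lambda(Z)$. This proves the claim.

\medskip
\emph{Case 1: $\Lambda(Z)=\partial\D$.} By Claim \ref{claim:cross}, every line crosses a line of $\cA$. Since the unit tangent bundle of $S$ is compact, there is $L$ such that every geodesic segment of length $L$ crosses a line of $\cA$ at an interior point.

Consider the number of lines of $\cA$ crossing a lift of a simple closed geodesic, counted modulo the stabilizer of that lift. This number is invariant under the action of $G$ on isotopy classes, and by the choice of $L$ it bounds the length. Thus every isotopy class has a finite $G$-orbit. The stabilizer of a filling pair of curves in the mapping class group is finite \cite{fm}, so $G_0=G\cap\homeo_0(S)$ has finite index in $G$.

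Let $\hat g$ be the natural lift of an element of $G_0$. If the distance from $z$ to $\hat g(z)$ were at least $KL$, then $K$ lines of $\cA$ would separate these points. Since $\hat g_*$ is the identity, this would contradict Claim \ref{claim:sep}. So the natural lifts have uniformly bounded displacement. By Lemma \ref{lem:bounded}, every curve is bounded.

\medskip
\emph{Case 2: $\Lambda(Z)\neq\partial\D$.} Let $\cB$ be the set of boundary lines of all the hulls $C(Z)$; if $Z$ is a single line, that line counts as its boundary. The stabilizer of $Z$ acts cocompactly on $C(Z)$ \cite{beardon}, so $\cB$ projects to finitely many closed geodesics. The set $\cB$ is determined by the endpoints of the lines of $\cA$, so every $\hat g_*$ permutes it.

No line of $\cA$ crosses a line of $\cB$. For if $A\in\cA$ crossed a boundary line of $C(Z)$, it would cross a line of $Z$ by Claim \ref{claim:cross}, and so it would be contained in $Z\subset C(Z)$. Applying Claim \ref{claim:cross} again, no line of $\cB$ separates two points of any $\Lambda(Z)$. In particular, lines of $\cB$ do not cross each other and do not meet the interior of any hull. So $\cB$ projects to finitely many \emph{simple} closed geodesics, whose classes are permuted by $G$. Let $\gamma$ be one of them. We show that $\gamma$ is bounded.

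Let $C_0,C_m\in\cL(\gamma)$ with $d_\gamma(C_0,C_m)=m\geq2K$, and let $C_1,\dots,C_{m-1}$ be the lines of $\cL(\gamma)$ separating them, in order. Fix a line $\ell$ through a point of $C_0$ and a point of $C_m$. For $0<j<m$, let $W_j$ be the open region between $C_{j-1}$ and $C_{j+1}$, and let $Z_j$ be a component whose hull has $C_j$ as a boundary line. We find a line $A_j\subset Z_j\cap W_j$ crossed by $\ell$.

If $Z_j=C_j$, take $A_j=C_j$. Otherwise, the interior of $C(Z_j)$ is adjacent to $C_j$ and misses $C_{j\pm1}$, so it lies in $W_j$. Each line of $Z_j$ is crossed by another one, so it lies in that interior. The line $\ell$ separates the endpoints of $C_j$, which belong to $\Lambda(Z_j)$, and Claim \ref{claim:cross} provides $A_j$.

The line $A_j$ misses $C_0$ and $C_m$, and $\ell$ crosses it between them, so it separates $C_0$ from $C_m$. The regions $W_j$ with $j$ odd are pairwise disjoint. Hence at least $\lfloor m/2\rfloor\geq K$ lines of $\cA$ separate $C_0$ from $C_m$. By Claim \ref{claim:sep},
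\[
\hat g(C_0)\cap\hat g_*C_m=\emptyset\qquad\text{for all }\hat g\in\hat G.
\]
This says that for each $g\in G$ the crossing number of $g(\gamma)$ with its geodesic representative is less than $2K$. Only finitely many geodesics occur, so $\gamma$ is bounded by Lemma \ref{lem:bounded}(1).
\end{proof}

\section{Fully essential limits: proof of Theorem \ref{th:limit}}\label{sec:limit}

Orbit closures in this section are taken in the space of continua.

\begin{proposition}\label{pro:dichotomy}
Let $G\subset\homeo(S)$ be a group and $X_0$ an essential continuum. Then either the orbit closure of $X_0$ contains a fully essential continuum, or $G$ has a bounded curve.
\end{proposition}

\begin{proof}
The orbit closure of $X_0$ consists of essential continua. Choose $X$ in it with $\kappa(X)$ maximal, and suppose that $X$ is not fully essential. Let $Y$ be a minimal carrier of $X$. By Lemma \ref{lem:carrier}(1), $Y\neq S$, so we can choose a component $\gamma$ of $\partial Y$.

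Let $\cO$ be the orbit closure of $X$, which is contained in that of $X_0$. On $\cO$ we have $\kappa\geq\kappa(X)$, by invariance and upper semicontinuity, and $\kappa\leq\kappa(X)$, by maximality. So $\kappa$ is constant on $\cO$.

Choose a minimal carrier for each element of $\cO$. The continua carried by a given subsurface form an open set, and $\cO$ is compact. Hence there are finitely many subsurfaces $Y_1,\dots,Y_k$, all with $\kappa(Y_i)=\kappa(X)$, such that every element of $\cO$ is carried by one of them.

Let $g\in G$, and choose $i$ such that $Y_i$ carries $g(X)$. Both $Y_i$ and $g(Y)$ are minimal carriers of $g(X)$. By Lemma \ref{lem:carrier}(2), $g(\gamma)$ is isotopic to a component $\gamma'$ of $\partial Y_i$ with $\delta(g(\gamma),\gamma')\leq1$. There are finitely many possible curves $\gamma'$, so $\gamma$ is bounded by Lemma \ref{lem:bounded}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
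By Proposition \ref{pro:descent}, $G'$ has no bounded curve. Let $\cO$ be the closure of the orbit of $(X_1,\dots,X_m)$ under the diagonal action of $G'$. It is compact and invariant, and the coordinates of its points are essential continua.

Suppose that $(X_1',\dots,X_m')\in\cO$ has its first $j$ coordinates fully essential, where $0\leq j<m$. By Proposition \ref{pro:dichotomy} there are $h_n\in G'$ such that $h_n(X'_{j+1})$ converges to a fully essential continuum. Pass to a subsequence along which all coordinates converge. The fully essential continua form a closed invariant set, so the limit is a point of $\cO$ whose first $j+1$ coordinates are fully essential. By induction, $\cO$ contains a point with all coordinates fully essential.
\end{proof}

\section{Bounded orbits: proofs of Theorems \ref{th:map} and \ref{th:group}}\label{sec:bounded}

\subsection{From a bounded curve to an invariant open set}

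The \emph{natural lift} of $g\in\homeo_0(S)$ to a finite covering is obtained by lifting an isotopy from the identity.

\begin{proposition}\label{pro:open}
If $G$ has a bounded curve, then some virtual lift $G'$ of $G$ preserves a connected open set which is essential but not fully essential. If $G\subset\homeo_0(S)$, then $G'$ can be taken to be the group of natural lifts of all elements of $G$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a bounded geodesic. We first reduce to the case where $\alpha$ is non-separating. If it separates, choose a homomorphism $H_1(S;\Z)\to\Z/2$ which is nonzero on the homology of each side. In the associated double covering each side has connected preimage, and $\alpha$ lifts to two non-separating curves. Let $\beta$ be one of them. A subgroup of finite index in $G$ lifts to this covering; if $G\subset\homeo_0(S)$ we use natural lifts. Since $\cL(\beta)\subset\cL(\alpha)$, we have $\delta(\beta,g'(\beta))\leq\delta(\alpha,g(\alpha))$ whenever a lift $g'$ of $g$ preserves the class of $\beta$. So $\beta$ is bounded for the lifted group, and we may replace $S$ by the double covering.

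Now let $\alpha$ be non-separating. Let $G_0\subset G$ be the subgroup of finite index that preserves the orientation of $S$ and the oriented class of $\alpha$. Choose $N$ with $\delta(\alpha,g(\alpha))\leq N$ on $G_0$. Let $S'$ be the cyclic covering of degree $n=2N+3$ defined by algebraic intersection with $\alpha$. The preimage of $\alpha$ consists of curves $\alpha_j$, $j\in\Z/n$, and its complement has components $\Sigma_j$, with $\Sigma_j$ bounded by $\alpha_j$ and $\alpha_{j+1}$. Each $\Sigma_j$ has positive genus, so the curves $\alpha_j$ are pairwise non-isotopic.

Every $g\in G_0$ has lifts to $S'$, and they commute with the deck group. Exactly one of them, $g'$, preserves the class of $\alpha_0$, and it then preserves the class of every $\alpha_j$. These lifts form a group $G'$. If $g\in\homeo_0(S)$, then $g'$ is its natural lift.

Label each line of $\cL(\alpha)$ by the index $j$ of the curve $\alpha_j$ to which it projects. If $d_\alpha(A,B)=1$, then $A$ and $B$ bound a common lift of some $\Sigma_j$, so their labels differ by at most $1$. It follows that $g'(\alpha_i)$ misses $\alpha_j$ whenever $i$ and $j$ are at distance greater than $N$ in $\Z/n$. In particular, $\alpha_{N+2}$ misses $g'(\alpha_0)$ and $g'(\alpha_1)$. So it is either contained in $g'(\Sigma_0)$ or disjoint from it.

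In the first case, $(g')^{-1}(\alpha_{N+2})$ would be a curve in $\Sigma_0$ isotopic to $\alpha_{N+2}$. The annulus between these two curves would contain $\alpha_0$ or $\alpha_1$, which is impossible. Thus the invariant open set
\[
V=\bigcup_{g'\in G'}g'(\Sigma_0)
\]
misses $\alpha_{N+2}$. Its component $U$ containing $\Sigma_0$ is therefore essential but not fully essential. Every component of $V$ has positive genus, so there are finitely many, and a subgroup of finite index in $G'$ preserves $U$.

Finally, suppose that $G\subset\homeo_0(S)$, so that $G_0=G$. Take curves $u,v\subset\Sigma_0$ with intersection number one. Each $g'(u)$ is isotopic to $u$, so it meets $v$. Hence $V=U$, and the whole of $G'$ preserves it.
\end{proof}

\subsection{Proof of Theorem \ref{th:group}}

(2)$\Rightarrow$(1). This follows from Lemma \ref{lem:bounded}(1) and Proposition \ref{pro:upper}.

\smallskip
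(1)$\Rightarrow$(2). Fix a compact essential annulus $E\subset S$ and a curve $a$ disjoint from it. Choose $R\geq1$ with $\fd(a,g(a))\leq R$ for all $g\in G$. Let $G'$ be the group of all lifts of elements of $G$ to $S_R$. Let $a_1,\dots,a_m$ and $E_1,\dots,E_l$ be the components of the preimages of $a$ and $E$. By Proposition \ref{pro:cover}, for every $g'\in G'$ there are $i$ and $j$ such that
\[
g'(a_i)\cap E_j=\emptyset.
\]

Suppose that $G$ has no bounded curve. By Theorem \ref{th:limit} there are $g_n\in G'$ such that, for every $i$, the curves $g_n(a_i)$ converge to a fully essential continuum $X_i$. Along a subsequence, the same pair $(i,j)$ works for all $g_n$. Then $X_i$ misses the interior of $E_j$, which contains a curve. This is a contradiction.

\smallskip
(2)$\Rightarrow$(3). This is Proposition \ref{pro:open}.

\smallskip
(3)$\Rightarrow$(2). Let $G'$ and $U\subset S'$ be as in (3). The set $U$ contains essential continua. None of them is fully essential, since otherwise $U$ would be. Choose an essential continuum $X\subset U$ with $\kappa(X)$ maximal, a minimal carrier $Y\neq S'$ of $X$, and a component $\gamma$ of $\partial Y$.

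Let $g\in G'$. Since $U$ is connected and invariant, it contains a continuum $X'\supset X\cup g(X)$. By monotonicity and maximality, $\kappa(X')=\kappa(X)$. So a minimal carrier $Y'$ of $X'$ is a minimal carrier of both $X$ and $g(X)$. Apply Lemma \ref{lem:carrier}(2) first to $g(Y)$ and $Y'$, and then to $Y'$ and $Y$. It shows that $g(\gamma)$ is isotopic to a component $\gamma'$ of $\partial Y$ with $\delta(g(\gamma),\gamma')\leq3$. Hence $\gamma$ is bounded for $G'$, and Proposition \ref{pro:descent} gives a bounded curve for $G$. \qed

\subsection{Proof of Theorem \ref{th:map}}

Apply the equivalence of (1) and (2) in Theorem \ref{th:group} to the group generated by $f$, and use Lemma \ref{lem:bounded}(3). \qed

\section{Area-preserving maps and minimal actions}\label{sec:applications}

\subsection{Proof of Corollary \ref{cor:area}}

In \cite{kt-fully}, a connected open set is called \emph{homotopically bounded} if any two of its points can be joined by an arc of uniformly bounded length which is homotopic, with fixed endpoints, into the set. An area-preserving $f\in\homeo_0(S)$ has \emph{fully essential dynamics} if none of the following holds:
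\begin{itemize}
\item[(i)] $\fix(f^n)$ is essential for some $n>0$;
\item[(ii)] the distance from $z$ to $\hat f^n(z)$ is bounded uniformly in $z\in\D$ and $n\in\Z$;
\item[(iii)] some homotopically bounded invariant connected open set is essential but not fully essential.
\end{itemize}
We use \cite[Theorem B]{kt-fully}: if $f\in\homeo_0(S)$ preserves area and $\fix(f)$ is inessential, then every invariant connected open set is homotopically bounded.

Let $f$ be as in the corollary, and let $f'$ be its natural lift to a finite covering. Preimages of inessential sets are inessential, so (i) fails for $f'$. If $f'$ satisfies (ii), then $f$ is elliptic by Theorem \ref{th:map}. If $f'$ satisfies (iii), then $f$ is elliptic by Theorem \ref{th:group}.

Conversely, suppose that $f$ is elliptic. By Theorem \ref{th:group} and Proposition \ref{pro:open}, the natural lift $f'$ to some finite covering preserves a connected open set which is essential but not fully essential. By the theorem just quoted, this set is homotopically bounded. So $f'$ satisfies (iii). \qed

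\subsection{Proof of Corollary \ref{cor:minimal}}

Suppose that $G$ has bounded orbits in $\fcg(S)$. Let $p\colon S'\to S$ and $U\subset S'$ be given by Theorem \ref{th:group}(3). The set $p(\partial U)$ is nonempty, compact and nowhere dense, and it is invariant under a subgroup of finite index in $G$. The union of its finitely many images is a nonempty proper closed $G$-invariant set. So $G$ is not minimal. \qed

\section{A final example}\label{sec:example}

We construct an area-preserving parabolic homeomorphism whose natural lift has only bounded orbits. It shows that the bound in Theorem \ref{th:map} must be uniform in $z$, and that rotation vectors do not detect ellipticity. As in the toral example of \cite{kt-example}, the dynamics takes place in a homotopically unbounded disk.

Let $\lambda$ be a minimal geodesic lamination whose complementary regions are ideal polygons. Let $r$ be a geodesic ray in one such region $D$, converging to an ideal vertex. The ray is asymptotic to a half-leaf, which is dense in $\lambda$, and $\lambda$ crosses every simple closed geodesic. So $r$ crosses each of them infinitely often.

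Enumerate the simple closed geodesics as $\alpha_1,\alpha_2,\dots$. Choose pairwise disjoint compact segments $r_n\subset r$ such that $r_n$ crosses each of $\alpha_1,\dots,\alpha_n$ at least $n$ times at interior points. Choose pairwise disjoint closed disks $D_n\subset D$ with $r_n\subset\inter D_n$. In each $D_n$ take a compactly supported Hamiltonian flow having $r_n$ as an orbit segment. Let $f_n$ be a time-$t_n$ map of this flow, where $t_n$ is chosen so that points travel a distance at most $1/n$ and some iterate of $f_n$ takes one endpoint of $r_n$ to the other.

Define $f$ as $f_n$ on $D_n$ and as the identity elsewhere. It is a bijective uniform limit of the maps $g_m=f_1\cdots f_m$, and the isotopies also converge uniformly. So $f$ is an area-preserving homeomorphism isotopic to the identity. Its natural lift preserves each lift of each $D_n$, so all of its orbits are bounded. However, the endpoints of a lift of $r_n$ lie in one orbit and are separated by at least $n$ lifts of $\alpha_i$, for every $i\leq n$. By Theorem \ref{th:map}, $f$ is not elliptic.

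To see that $f$ is not hyperbolic, write $f=g_mh_m$. The two factors commute. The map $g_m$ is supported in finitely many disjoint disks, so it fixes a curve, and the iterates of its natural lift have uniformly bounded displacement. The natural lift of $h_m^k$ moves points by at most $k/m$. Fix a simple closed geodesic $\alpha$. The proof of Lemma \ref{lem:bounded}(3) and Proposition \ref{pro:upper} give
\[
\fd(\alpha,f^k(\alpha))\leq\fd(\alpha,g_m^k(\alpha))+\fd(\alpha,h_m^k(\alpha))\leq C_m+Ck/m,
\]
where $C$ depends only on $\alpha$, and $C_m$ does not depend on $k$. Since $m$ is arbitrary, the drift of $f$ is zero, and $f$ is parabolic. The same decomposition shows that the displacement of $\hat f^k$ is uniformly sublinear in $k$, so the rotation set of $f$ is trivial.

Finally, consider the group generated by all the maps $f_n$. Each of its finitely generated subgroups fixes a curve. The group itself has no bounded curve, so by Theorem \ref{th:group} its orbits in $\fcg(S)$ are unbounded.

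\end{document}
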